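\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\interior}{int}
\def\dH{\dim_{\rm H}}
\def\dL{\dim_{\rm L}}
\def\bR{\mathbb{R}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\ME{\mathcal{M}_{\rm E}}
\def\eps{\varepsilon}

\begin{document}

\title{Dimension of limit sets for expanding maps of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hausdorff dimension of a $C^\infty$ repeller on a surface is the supremum of the dimensions of its ergodic measures. The supremum need not be attained, and the statement fails in every finite smoothness class. For irreducible $C^{1+\alpha}$ repellers the dimension is the zero of the subadditive pressure.
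\end{abstract}

\maketitle

\section{Introduction}

Take a smooth expanding map and look at the points whose orbits never leave a given region. On an interval, the size of this limit set can be read off from the dynamics. Its Hausdorff dimension is the first zero of the pressure, and it is also the supremum of the dimensions of the ergodic measures. Gelfert and Rams~\cite{GR} showed that both formulae hold even for $C^{1+\rm Lip}$ Markov systems that are only expansive. In dimension three both can fail: Das and Simmons~\cite{DS} found a self-affine repeller whose dimension is strictly larger than that supremum.

This leaves surfaces. Gatzouras and Peres~\cite{GP} conjectured that every repeller carries an ergodic measure of full dimension. The planar case of the conjecture, and of its weaker form with a supremum, is posed as a question in~\cite{DS}. Positive answers are known for self-affine carpets~\cite{McM,LG,KP,Bar} and for certain nonlinear skew products~\cite{GP,Luz}. For separated, strongly irreducible self-affine sets, both formulae follow from the work of B\'ar\'any, Hochman and Rapaport~\cite{BHR} and of Morris and Shmerkin~\cite{MS}. For nonlinear maps the zero of the subadditive pressure is an upper bound~\cite{Fal,Zha,FS1}, and it is the true value for almost every member of some special families~\cite{FS2}.

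This paper treats arbitrary repellers on surfaces (see Section~\ref{sec:prelim} for the definitions). No domination, bunching or transversality is assumed. The main result is the following.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be a repeller of a $C^\infty$ map of a surface. Then
\[
\dH\Lambda=\sup\{\dH\mu\colon\mu\in\ME\},
\]
where $\ME$ is the set of erg\-od\-ic invariant probability measures on $\Lambda$.
\end{theorem}

Finite smoothness does not suffice, and the supremum cannot be replaced by a maximum. The next two examples show this, and each of them disproves the Gatzouras--Peres conjecture in the plane. Both are limit sets of finitely many contracting embeddings of a square with disjoint images. They are constructed at the end of Section~\ref{sec:proof}.

\begin{example}\label{ex:gap}
For every finite $r$ there is a $C^r$ repeller $\Lambda\subset\bR^2$ with $\dH\Lambda>\sup\{\dH\mu\colon\mu\in\ME\}$.
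\end{example}

\begin{example}\label{ex:max}
There is a $C^\infty$ repeller $\Lambda\subset\bR^2$ with $\dH\mu<\dH\Lambda$ for every $\mu\in\ME$.
\end{example}

The carpets show that the pressure formula can fail when the strongly expanded direction belongs to an invariant line field. The principal step towards Theorem~\ref{thm:main} is to prove that invariant fields of one or two lines are the only obstruction. This step needs much less smoothness.

\begin{theorem}\label{thm:bowen}
Let $\Lambda$ be an irreducible repeller of a $C^{1+\alpha}$ map of a surface, and let $t_0$ be the zero of the subadditive pressure. Then
\[
\dH\Lambda=\dim_{\rm B}\Lambda=t_0=\sup\{\dH\mu\colon\mu\in\ME\}.
\]
\end{theorem}

Theorem~\ref{thm:bowen} is a nonlinear version of the dimension formula of~\cite{BHR}. It applies to generic iterated function systems with disjoint images (Corollary~\ref{cor:generic}). It also extends the dichotomy of Ren and Shen~\cite{RS} for Weierstrass-type graphs from analytic to $C^{1+\alpha}$ functions (Corollary~\ref{cor:weier}).

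The paper is arranged as follows. Section~\ref{sec:prelim} fixes the setting. In Section~\ref{sec:dom} we estimate the dimension of Bernoulli measures for systems that preserve a cone. In Section~\ref{sec:web} we show that a drop in dimension produces an invariant field of lines, and we prove Theorem~\ref{thm:bowen}. Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:main} and the two examples.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. Shannon entropy and mutual information are denoted by $H$ and $I$.

\subsection{Repellers}

Let $U$ be an open subset of a Riemannian surface $M$, and let $f\colon U\to M$ be $C^{1+\alpha}$. An infinite compact set $\Lambda$ is a \emph{repeller} if
\[
f(\Lambda)=\Lambda=\{x\colon f^n(x)\in U\text{ for all }n\ge0\},
\]
$\|Df(x)^{-1}\|<1$ on $\Lambda$, and $f|\Lambda$ is transitive.

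We use the following standard facts (see~\cite{PU}). The set $\Lambda$ is perfect. There are $\delta>0$ and $\lambda<1$ such that, for $x\in\Lambda$, the map $f^n$ has an inverse \emph{branch} $f_x^{-n}$ on $B(f^n(x),\delta)$ which sends $f^n(x)$ to $x$. This branch sends $\Lambda$ into $\Lambda$, its derivative has norm at most $\lambda^n$, and its Jacobian has bounded distortion. Different branches of $f^n$ on a connected set have disjoint images. Finally, for any $x,y\in\Lambda$ there are branches on $B(x,\delta)$ whose images lie in any given neighbourhood of $y$. In particular,
\begin{equation}\label{dense}
\text{the preimages of every point of $\Lambda$ are dense in $\Lambda$.}
\end{equation}

A \emph{web} with $k\in\{1,2\}$ lines assigns continuously to each $x\in\Lambda$ a set $W(x)$ of $k$ distinct lines in $T_xM$, so that $Df(x)W(x)=W(f(x))$. It is \emph{smooth} if near every point of $\Lambda$ its lines are restrictions of $C^\infty$ line fields. If the multipliers of a periodic point have different moduli, we call the eigenline of the larger one \emph{strong}. The repeller is \emph{irreducible} if no web contains the strong eigenline of a periodic point.

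\subsection{Topological pressure}

For a matrix $A$ with singular values $\alpha_1\ge\alpha_2$ and for $t\in[0,2]$, put $\varphi^t(A)=\min\{\alpha_1^t,\alpha_1\alpha_2^{t-1}\}$. Let $P(t)$ be the topological pressure of the subadditive sequence $\log\varphi^t((Df^n)^{-1})$, and let $t_0$ be its zero. For $\mu\in\ME$ with entropy $h$ and Lyapunov exponents $\chi_1\le\chi_2$, put
\[
\dL\mu=\min\Big\{\frac h{\chi_1},\,1+\frac{h-\chi_1}{\chi_2}\Big\}.
\]
The subadditive variational principle~\cite{CFH} gives $t_0=\sup_{\ME}\dL\mu$. By~\cite{FS1}, the upper box dimension of a $C^1$ repeller is at most $t_0$. Writing $D=\sup_{\ME}\dH\mu$, we therefore have
\begin{equation}\label{chain}
D\le\dH\Lambda\le\overline{\dim}_{\rm B}\Lambda\le t_0=\sup_{\mu\in\ME}\dL\mu .
\end{equation}
At a typical point, the Bowen ball of order $n$ contains a ball of radius $2^{-n\chi_2-o(n)}$. Hence the Brin--Katok formula yields
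\begin{equation}\label{trivial}
\dH\mu\ge h/\chi_2 .
\end{equation}

\subsection{Iterated function systems}

A \emph{box} $\Delta$ is a small closed neighbourhood of a point of $\Lambda$ which is convex in a chosen smooth chart. A \emph{loop} is a branch that maps $\Delta$ into $\interior\Delta$. A \emph{system} is a finite set $\Phi=\{g_1,\dots,g_N\}$ of loops which are branches of the same iterate $f^n$. For a word $w=w_1\dots w_k$ we write $g_w=g_{w_1}\circ\dots\circ g_{w_k}$.

The sets $g_i(\Delta)$ are disjoint, and the limit set of $\Phi$ lies in $\Lambda$. Let $\mu_\Phi$ be the Bernoulli measure with equal weights on this limit set. Its entropy $\log N$ and its exponents are taken with respect to $f^n$. The average of its images under $f^0,\dots,f^{n-1}$ lies in $\ME$ and has the same $\dH$ and $\dL$. In particular $\dH\mu_\Phi\le D$.

\section{Dominated systems}\label{sec:dom}

Let $\cC_s=\{v\in\bR^2\colon|v_2|\le s|v_1|\}$. A system is \emph{dominated} if, in the chart of its box,
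\begin{equation}\label{cone}
Dg_i(z)\,\cC_1\subset\cC_{1/2}\qquad\text{for all $i$ and all }z\in\Delta.
\end{equation}
In this section we fix a dominated system $\Phi$ and write $\mu=\mu_\Phi$ and $h=\log N$. Constants may depend on $\Phi$.

\subsection{Projections}

Fix $p\in\Delta$, and let $\alpha_1(w)\ge\alpha_2(w)$ be the singular values of $Dg_w(p)$. By~\eqref{cone}, pulling back by $g_i$ sends a covector $(1,s)$ with $|s|<2$ to a multiple of one with $|s|<1$. So it contracts the Hilbert metric on these slopes uniformly. Since $Dg_i$ is H\"older, the usual distortion argument shows that:
\begin{itemize}
\item the singular values of $Dg_w(z)$ are $\asymp\alpha_i(w)$ for all $z\in\Delta$;
\item $\alpha_i(ww')\asymp\alpha_i(w)\alpha_i(w')$;
\item $\alpha_2(w)/\alpha_1(w)$ decays exponentially with the length of $w$.
\end{itemize}

For a \emph{past} $\theta=(\dots\theta_{-1}\theta_0)$, let $u_n$ be the first coordinate of $g_{\theta_{-n}\dots\theta_0}$ and put
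\[
\pi_\theta=\lim_{n\to\infty}\frac{u_n-u_n(p)}{\partial_1u_n(p)} .
\]
The derivative $\partial_1u_n$ is a product with one factor for each symbol. The logarithm of the factor of $\theta_{-j}$ converges as $n\to\infty$, and its oscillation on $\Delta$ is exponentially small in $j$. Hence the limit exists in $C^1(\Delta)$, uniformly in $\theta$. It depends continuously on $\theta$ and satisfies
\begin{equation}\label{pi}
\partial_1\pi_\theta\asymp1,\qquad|\partial_2\pi_\theta|\le\partial_1\pi_\theta,\qquad
\pi_\theta\circ g_w=a\,\pi_{\theta w}+b,
\end{equation}
where $a$ and $b$ are constants and $|a|\asymp\alpha_1(w)$.

Let $(\theta,\omega)$, with $\omega=(\omega_1\omega_2\dots)$, be a two-sided sequence of independent uniform symbols, and let $\sigma$ be the shift. The point $Z$ coded by $\omega$ has law $\mu$. Write $\mu_\theta$ for the image of $\mu$ under $\pi_\theta$. The next statement is of Ledrappier--Young type~\cite{LY}, and its proof follows~\cite{FH,BK}.

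\begin{proposition}\label{prop:LY}
Almost surely, the local dimension of $\mu_\theta$ at $\pi_\theta(Z)$ exists and equals
\[
\gamma=\frac{h-H(\omega_1\mid\theta,\pi_\theta(Z))}{\chi_1},
\]
and the lower local dimension of $\mu$ at $Z$ is at least $\gamma+(h-\gamma\chi_1)/\chi_2$.
\end{proposition}

\begin{proof}
Let $w=\omega_1\dots\omega_n$ and $J_n=\pi_\theta(g_w\Delta)$. This interval has length $\asymp\alpha_1(w)=2^{-n\chi_1+o(n)}$, and it contains an interval of comparable length centred at $\pi_\theta(Z)$. Put
\[
F_n=-\log\frac{\mu(g_{\omega_1}\Delta\cap\pi_\theta^{-1}J_n)}{\mu_\theta(J_n)} .
\]
By~\eqref{pi} the numerator equals $N^{-1}\mu_{\theta\omega_1}(J_{n-1}\circ\sigma)$. Therefore
\[
-\log\mu_\theta(J_n)=nh-\sum_{k=0}^{n-1}F_{n-k}\circ\sigma^k .
\]
By differentiation of measures on the line, $F_n$ converges almost surely to a function with mean $H(\omega_1\mid\theta,\pi_\theta(Z))$. A finite family of intervals has a subcover of multiplicity two, so $\bP(\sup_nF_n>t)\le2N2^{-t}$. Maker's ergodic theorem now gives the first claim.

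For a small constant $c$, the ball $B(Z,c\alpha_2(w))$ lies in $g_w(\Delta)$. By~\eqref{pi} its measure is at most
\[
N^{-n}\mu_{\theta w}\big(B(\pi_{\theta w}(Z\circ\sigma^n),\,C\alpha_2(w)/\alpha_1(w))\big).
\]
Take a set of positive probability on which the convergence in the first claim is uniform. At the times $n$ when $\sigma^n(\theta,\omega)$ lies in this set, the bound is $2^{-nh-n\gamma(\chi_2-\chi_1)+o(n)}$. The ratio of consecutive such times tends to $1$, and the second claim follows.
\end{proof}

For a random variable $X$ in $\bR$ or $\bR^2$, write $X_j=\lfloor2^jX\rfloor$. For discrete random variables, $\bP(X\mid T)$ denotes the conditional probability of the value actually taken by $X$.

\begin{lemma}\label{lem:uniform}
Let $\eps>0$, let $\ell\ge\ell_0(\eps)$, and let $j\ge j_0(\ell)$. Fix any past $\theta$ and put $X=\pi_\theta(Z)$. Then, both for $T=X_j$ and for $T=Z_j$, we have $\bP(X_{j+\ell}\mid T)\le2^{-(\gamma-\eps)\ell}$ with probability at least $1-\eps$.
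\end{lemma}

\begin{proof}
Let $w$ be the shortest prefix of $\omega$ with $\alpha_1(w)\le2^{-j}$. Then $Z=g_w(Z')$, where $Z'$ has law $\mu$ and is independent of $w$. By~\eqref{pi},
\[
\bP(X_{j+\ell}\mid w)\le\mu_{\theta w}\big(B(\pi_{\theta w}(Z'),C2^{-\ell})\big).
\]
Choose $k$ so that the last $k$ symbols of a past determine its projection up to $2^{-\ell}$. For large $j$ the word $w$ is longer than $k$. If $w=w'u$ with $u$ a given word of length $k$, then $\alpha_1(w')\asymp2^{-j}/\alpha_1(u)$. Every sequence has boundedly many such prefixes $w'$, so $w$ ends with $u$ with probability $\lesssim N^{-k}$. Thus, at the cost of a bounded factor in probability and a larger $C$, we may replace $\theta w$ by a random past. Proposition~\ref{prop:LY} then gives $\bP(X_{j+\ell}\mid w)\le2^{-(\gamma-\eps/2)\ell}$ with probability tending to $1$ as $\ell\to\infty$.

Each $w$ is compatible with boundedly many values of $T$. Hence the ratio $\bP(X_{j+\ell}\mid T)/\bP(X_{j+\ell}\mid w)$ has bounded expectation. Markov's inequality completes the proof.
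\end{proof}

\subsection{An entropy inequality}

Hochman~\cite{Hoc} proved that convolution with a measure of positive entropy increases the entropy of a porous measure. We need a version for summands that are only nearly independent, and we prove it directly. As in~\cite{Hoc,Kit}, entropy is controlled through conditional variances at all scales.

Call $F\subset\bR$ \emph{$(i,\ell)$-thin} if its $2^i$-neighbourhood fills at most half of every dyadic interval of length $2^{i+\ell}$.

\begin{lemma}\label{lem:sum}
For every $c>0$ there is $\eta>0$, and for every $\ell$ there is $\eps>0$, such that the following holds for large $m$. Let $\cG$ be a finite partition. Let $X$ and $Y$ be bounded integer-valued random variables with $0\le Y<2^m$, and put $S=X+Y$. For $1\le i\le m$ let $F_i$ be an $(i,\ell)$-thin set, which may depend on the atom of $\cG$. If
\[
\sum_{i=1}^m\bP(S\notin F_i)\le\eta m
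\quad\text{and}\quad
I(X;Y\mid\cG)+I(S;Y\mid\cG)\le\eps m,
\]
then $H(Y\mid\cG)\le cm$.
\end{lemma}

\begin{proof}
Let $\cG_i$ be the partition generated by $\cG$ and $\lfloor Y/2^i\rfloor$. Put $\bar Y_i=\bE(Y\mid\cG_i)$ and $\xi_i=2^{-i}(Y-\bar Y_i)\in[-1,1]$. By thinness there is a $2^{-i}$-Lipschitz function $\psi_i$ which has slope $2^{-i}$ on the $2^i$-neighbourhood of $F_i$ and vanishes at the multiples of $2^{i+\ell}$. In particular $|\psi_i|\le2^\ell$.

The product $(\psi_i(S)-\psi_i(X+\bar Y_i))\,\xi_i$ equals $\xi_i^2$ if $S\in F_i$, and is always at least $-1$. So
\[
\bE\xi_i^2\le2\,\bP(S\notin F_i)+|\bE\,\psi_i(S)\xi_i|+|\bE\,\psi_i(X+\bar Y_i)\xi_i| .
\]
For $L\ge1$, the variable $\xi_i$ is within $2^{-L}$ of $\bE(\xi_i\mid\cG_{i-L})$, which has mean zero on each atom of $\cG_i$. Pinsker's inequality on these atoms gives
\[
|\bE\,\psi_i(S)\xi_i|\le2^\ell\Big(2^{-L}+\sqrt{2I(S;\cG_{i-L}\mid\cG_i)}\Big).
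\]
The last term of the previous display obeys the same bound with $X$ in place of $S$. By the chain rule, $\sum_iI(S;\cG_{i-L}\mid\cG_i)\le L\,I(S;Y\mid\cG)$, and likewise for $X$. Hence
\[
\frac1m\sum_{i=1}^m\bE\xi_i^2\le2\eta+2^{\ell+1}\big(2^{-L}+\sqrt{2L\eps}\big)\le3\eta,
\]
if we take first $L$ large and then $\eps$ small.

Let $k\ge1$. Unless $|\xi_i|>2^{-k}$, the number $\lfloor Y/2^{i-k}\rfloor$ is within $1$ of $\lfloor\bar Y_i/2^{i-k}\rfloor$. Therefore $H(\cG_{i-k}\mid\cG_i)\le3+k4^k\,\bE\xi_i^2$. Summing over $i$ and dividing by $k$, we get
\[
H(Y\mid\cG)\le k+3m/k+3\cdot4^k\eta m .
\]
It remains to choose $k$ and then $\eta$ in terms of $c$.
\end{proof}

\subsection{Twisting systems}

We call $\Phi$ \emph{twisting} if $d\pi_\theta\wedge d\pi_{\theta'}\ne0$ at some point of its limit set, for some pasts $\theta$ and $\theta'$. The next proof compares two nearly parallel projections inside a thin tube. This device comes from the projection theorems of Orponen~\cite{Orp} and Wu~\cite{Wu}.

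\begin{proposition}\label{prop:twist}
If $\Phi$ is dominated and twisting, then $\dH\mu\ge\dL\mu$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:LY} it is enough to show that $\gamma\ge\min\{1,h/\chi_1\}$. Suppose not. Then $\gamma<1$, and the lower local dimension of $\mu$ is almost everywhere at least $\gamma+2c$ for some $c>0$.

Let $w$ be a long prefix of the code of a point at which $d\pi_\theta\wedge d\pi_{\theta'}\neq0$. By~\eqref{pi}, $|d\pi_{\theta w}\wedge d\pi_{\theta'w}|\asymp\alpha_2(w)/\alpha_1(w)$ on all of $\Delta$. This persists for nearby pasts. So, renaming, for arbitrarily large $m$ there are pasts $\theta,\theta'$ such that $\mu_\theta$ and $\mu_{\theta'}$ have exact dimension $\gamma$ and
\begin{equation}\label{angle}
|d\pi_\theta\wedge d\pi_{\theta'}|\asymp2^{-m}\quad\text{on }\Delta .
\end{equation}
All implied constants in this proof are independent of $m$.

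Put $X=\pi_\theta(Z)$ and $S=\pi_{\theta'}(Z)$. We shall average over $n\in\{n_0,\dots,n_1\}$, where $n_0$ is large in terms of $m$ and $n_1\to\infty$. For fixed $k$, the averages of $H(X_{n+k}\mid X_n)$ and $H(S_{n+k}\mid S_n)$ tend to $\gamma k$. The average of $H(Z_{n+k}\mid Z_n)$ has lower limit at least $(\gamma+2c)k$.

\emph{Thin sets.} Let $\eta$ be given by Lemma~\ref{lem:sum}. Call a dyadic interval of length $2^{-n-\ell}$ \emph{heavy} if it carries at least the fraction $2^{-(1+\gamma)\ell/2}$ of the $\mu_{\theta'}$-mass of its ancestor of length $2^{-n}$. Let $p_n$ be the probability that $S$ is not in such an interval. Lemma~\ref{lem:uniform}, applied with a small $\eps'$, gives
\[
\ell^{-1}H(S_{n+\ell}\mid S_n)\ge\gamma-2\eps'+\tfrac12(1-\gamma)p_n .
\]
So we can fix $\ell$, independently of $m$, such that the average of $p_n$ is eventually less than $\eta/2$. We also require $3\cdot2^{(1+\gamma)\ell/2}+2\le2^{\ell-1}$. Let $F_i$ be the union of the heavy intervals of length $2^{i-n-2m}$, dilated by $2^{n+2m}$. Then $F_i$ is $(i,\ell)$-thin. Let $\eps$ be given by Lemma~\ref{lem:sum} for this $\ell$.

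\emph{The sum.} On the dyadic square of side $2^{-n}$ containing $Z$, let $\kappa$ be the value of $\partial_1\pi_{\theta'}/\partial_1\pi_\theta$ at the centre, and put $G=\pi_{\theta'}-\kappa\pi_\theta$. By~\eqref{angle}, if $n_0$ is large then $(\pi_\theta,2^mG)$ is uniformly bi-Lipschitz on this square. Let $\cG$ be generated by $Z_n$ and $X_{n+m}$, and put
\[
S^*=S_{n+2m},\qquad X^*=\lfloor\kappa X_{n+2m}\rfloor+b,\qquad Y^*=S^*-X^* .
\]
Then $Y^*=2^{n+2m}G(Z)-b+O(1)$. We choose the integer $b$, depending on the square, so that $0\le Y^*<2^{m'}$ with $m'=m+O(1)$.

Up to boundedly many possibilities, $(\cG,Y^*)$ and $Z_{n+m}$ determine each other, and $\cG$ determines $S_{n+m}$. Consequently
\begin{align*}
H(Y^*\mid\cG)&\ge H(Z_{n+m}\mid Z_n)-H(X_{n+m}\mid X_n)-O(1),\\
I(X^*;Y^*\mid\cG)&\le H(X_{n+2m}\mid X_{n+m})-H(X_{n+2m}\mid Z_{n+m})+O(1),\\
I(S^*;Y^*\mid\cG)&\le H(S_{n+2m}\mid S_{n+m})-H(S_{n+2m}\mid Z_{n+m})+O(1).
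\end{align*}
By Lemma~\ref{lem:uniform} with $m$ in place of $\ell$, the entropies subtracted in the last two lines are at least $\gamma m-o(m)$.

Now let $n$ be uniformly distributed on $\{n_0,\dots,n_1\}$, independently of $Z$, and include it in $\cG$. This averages the three inequalities. Both mutual informations become $o(m)$, so for large $m$ the hypotheses of Lemma~\ref{lem:sum} hold with $m'$ in place of $m$. But $H(Y^*\mid\cG)\ge2cm-O(1)$, which contradicts that lemma.
\end{proof}

\section{Invariant webs}\label{sec:web}

The aim of this section is Theorem~\ref{thm:bowen}. We first approximate an ergodic measure by a dominated system. We then try to make this system twisting by adding one loop. If that is impossible, we obtain a web.

The approximation is Katok's horseshoe construction. For repellers it was carried out in~\cite{CPZ}, and we give the form that we need.

\begin{lemma}\label{lem:katok}
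Let $\mu\in\ME$ have exponents $\chi_1<\chi_2$, and let $0<t<\dL\mu$. Then there is a dominated system $\Phi$ with $\dL\mu_\Phi>t$. If $E$ is a web with one line along which $\mu$ has exponent $\chi_1$, we can also arrange that $E\subset\cC_{1/2}$ on $\Lambda\cap\Delta$.
\end{lemma}

\begin{proof}
Let $\eps>0$ be small. We apply the Oseledets--Pesin reduction theorem \cite[Supplement]{KH} on the natural extension $(\hat f,\hat\mu)$. It gives measurable frames $L(\hat x)\colon\bR^2\to T_xM$ in which $Df$ is diagonal, with entries of modulus $2^{\chi_1\pm\eps}$ and $2^{\chi_2\pm\eps}$. Moreover $\|L^{\pm1}\|\le K$ for a function $K$ with $K\circ\hat f^{\pm1}\le2^\eps K$.

Fix $K_0$ with $\hat\mu(K\le K_0)>0$, and a point $(p,L_0)$ in the support of the law of $(x,L(\hat x))$ on this set. Take a chart at $p$ in which $L_0$ is the identity, and let $\Delta$ be a small disc about $p$. If $E$ is given, then $E(p)$ is horizontal, which proves the last claim. Let $G$ be a set of positive measure on which $K\le K_0$, the point $x$ is much closer to $p$ than to $\partial\Delta$, the frame $L$ is close to the identity, and the convergence in the Brin--Katok formula is uniform.

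For infinitely many $n$ we have $\hat\mu(G\cap\hat f^{-n}G)\ge\hat\mu(G)^2/2$. For $\hat x$ in this intersection and $n$ large, $f_x^{-n}$ is a loop on $\Delta$ whose image has measure at most $2^{-n(h-\eps)}$. So these loops form a system with $\gtrsim2^{n(h-\eps)}$ elements.

In the frames along the orbit of $\hat x$, the derivative of $f_x^{-n}$ at any point of $\Delta$ is a product of $n$ matrices. The $j$-th differs from a diagonal matrix with entries of modulus $2^{-\chi_i\pm\eps}$ by at most
\[
CK_0^2\,2^{2\eps(n-j)}(\lambda^{n-j}\diam\Delta)^\alpha .
\]
This is uniformly small when $\eps$ and then $\Delta$ are small. So for large $n$ the product maps $\cC_2$ into $\cC_{1/4}$. It multiplies lengths in $\cC_2$ by $2^{-n(\chi_1+O(\eps))}$ and areas by $2^{-n(\chi_1+\chi_2+O(\eps))}$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:web}
Suppose that $\mu\in\ME$ and $\dL\mu>D$. Then some web $W$ contains the strong eigenline of a periodic point, and $W$ is smooth if $f$ is $C^\infty$. If $E$ is a web with one line along which $\mu$ has exponent $\chi_1$, then $W$ can be chosen different from $E$.
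\end{proposition}

\begin{proof}
By~\eqref{trivial} we have $\chi_1<\chi_2$. Lemma~\ref{lem:katok} gives a dominated system $\Phi$ with $\dL\mu_\Phi>D$. Pick $a\in\Phi$ and let $q$ be its fixed point. Let $E^{uu}$ be the strong eigenline at $q$, and let $E^u\subset\cC_{1/2}$ be the other eigenline.

For a line field $\xi$ and a branch $c$, write $c^*\xi(x)=Dc(x)^{-1}\xi(c(x))$. We take $\xi=\ker d\pi_{\dots aaa}$ on $\Delta$. Then $a^*\xi=\xi$ and $\xi(q)=E^{uu}$. By~\eqref{pi}, lines transverse to $\xi$ converge to $E^u$ under $Da^k$, uniformly on compact sets. The field $\xi$ is the invariant section of a fibre contraction over the expanding map $a^{-1}$. So it is $C^\infty$ when $f$ is, by the section theorem~\cite{HPS}. For $x\in\Lambda$ put
\[
W(x)=\{c^*\xi(x)\colon c\text{ is a branch defined at $x$ with }c(x)\in\interior\Delta\}.
\]

We claim that $W(q)\subset\{E^u,E^{uu}\}$. Suppose that $c^*\xi(q)$ is a third line, and consider $b=a^k\circ c\circ a^l$. For large $l$, the map $Da^l$ sends $\cC_1$ close to $E^u$, and $Dc$ then sends it to lines transverse to $\xi$. So for large $k$ the loop $b$ satisfies~\eqref{cone}. Also
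\[
b^*\xi(q)=Da(q)^{-l}\,c^*\xi(q)\ne\xi(q).
\]
Consider the dominated systems
\[
\Phi_n=\{g_w\circ b\colon w\text{ has length }n\}\cup\{b\circ a^n\}.
\]
As $n\to\infty$ we have $\dL\mu_{\Phi_n}\to\dL\mu_\Phi$, and the fixed point of $a^n\circ b$ tends to $q$. For pasts of $\Phi_n$ ending with $a^n\circ b$, the field $\ker d\pi_\theta$ tends uniformly to $b^*\xi$. For pasts ending with $b\circ a^n$ it tends to $\xi$. Hence $\Phi_n$ is twisting for large $n$. Proposition~\ref{prop:twist} then gives $\dH\mu_{\Phi_n}>D$, which is absurd. This proves the claim.

For each $k$ the set $\{x\colon\#W(x)\ge k\}$ is open in $\Lambda$, and $Df(x)W(x)\subset W(f(x))$. By~\eqref{dense} this set is empty or equal to $\Lambda$. So $\#W$ is constant, equal to $1$ or $2$, and $W$ is invariant. Locally it consists of fields $c^*\xi$, so it is a web with the required regularity. Finally $E^{uu}\in W(q)$, and $E^{uu}\not\subset\cC_{1/2}$ by~\eqref{pi}. This gives the last assertion.
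\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bowen}]
By Proposition~\ref{prop:web}, $\dL\mu\le D$ for all $\mu\in\ME$. So equality holds throughout~\eqref{chain}.
\end{proof}

\begin{corollary}\label{cor:generic}
Let $2\le r\le\infty$ and $N\ge2$. Consider the $N$-tuples of $C^r$ contracting embeddings of a closed disc into its interior with disjoint images. For a residual set of them, the limit set has Hausdorff and box dimension $t_0$.
\end{corollary}

\begin{proof}
Let $w$ be a word that is not a proper power, and let $q$ be the fixed point of $a=g_w$. On an open dense set of tuples, the multipliers at $q$ are either non-real or of different moduli. In the second case define $\xi$ near $q$ as above, and extend it to the disc by $a^*\xi=\xi$.

Suppose that a web contains $E^{uu}$ at $q$. Then it contains $\xi$ everywhere, because all other lines converge to $E^u$ under $Da^k$. At $q$ it consists of eigenlines. Hence $g_i^*\xi(q)\in\{E^u,E^{uu}\}$ for every $i$. This condition is closed. It is destroyed by a small perturbation of $g_i$ near $q$, with $i$ different from the last letter of $w$, which keeps $g_i(q)$ and rotates $Dg_i(q)$. Intersecting over all $w$, we see that irreducibility is residual.
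\end{proof}

\begin{corollary}\label{cor:weier}
Let $b\ge2$ be an integer, let $1/b<a<1$, and let $\phi\in C^{1+\alpha}(\bR/\mathbb Z)$. Then either $F(x)=\sum_{n\ge0}a^n\phi(b^nx)$ is $C^1$, or its graph has Hausdorff dimension $2+\log a/\log b$.
\end{corollary}

\begin{proof}
In a suitable metric the graph is a repeller of $(x,y)\mapsto(bx,(y-\phi(x))/a)$, and $t_0=2+\log a/\log b$. Strong eigenlines are not vertical. Suppose that a web contains one. By~\eqref{dense} the number of its non-vertical lines is constant. Their mean slope $u$ is continuous and satisfies $u(x)=\phi'(x)+ab\,u(bx)$. Since $ab\ne1$, we have $\int u=0$. A suitable primitive $U$ of $u$ is then periodic and satisfies $U(x)=\phi(x)+aU(bx)$. Hence $F=U$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $f$ be $C^\infty$. By~\eqref{chain} and Proposition~\ref{prop:web} we may assume that there is a smooth web $W$. We take $W$ with two lines if this is possible. By~\eqref{dense}, two different webs with one line differ at every point. So if $W$ has one line, it is the only smooth web.

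Suppose first that a non-empty open subset of $\Lambda$ lies on a smooth curve. By~\eqref{dense} the same holds near every point of $\Lambda$, and the tangent lines form a continuous invariant field $T$. A Bowen ball in $\Lambda$ is then squeezed between balls in $\Lambda$ of radii $2^{\pm o(n)}\|Df^n|_T\|^{-1}$. So the classical conformal argument applies (see~\cite{GP,PU}). It bounds $\dH\Lambda$ by the zero of $t\mapsto P(-t\log\|Df|_T\|)$ and gives $\dH\mu=h/\int\log\|Df|_T\|\,d\mu$. The variational principle then yields $D=\dH\Lambda$.

From now on we exclude this case. Then
\begin{equation}\label{flat}
\begin{gathered}
\text{a smooth function that vanishes on an open subset of $\Lambda$}\\
\text{vanishes there to infinite order.}
\end{gathered}
\end{equation}
Indeed, its gradient must vanish there by the implicit function theorem, and we can repeat the argument.

\subsection{The shape of the branches}

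Cover $\Lambda$ by finitely many smooth charts in which a line of $W$ is vertical and the other line, if there is one, is horizontal. With two lines we include both orders of the coordinates. We decrease $\delta$ so that every $\delta$-ball centred on $\Lambda$ lies in one of these charts.

For $x\in\Lambda$ and $E\in W(x)$ put
\[
V_n=\|Df^n(x)|_E\|^{-1},\qquad A_n=\frac1{V_n\,|\det Df^n(x)|},\qquad K_n=\sum_{j=0}^n\frac{V_j}{A_j}.
\]
These numbers have bounded distortion on $\Lambda\cap f_x^{-n}B(f^n(x),\delta)$. Along the orbit of $x$ we use charts centred at $f^j(x)$ in which $Df^j(x)E$ is vertical.

\begin{lemma}\label{lem:shape}
For $z\in B(f^n(x),\delta)$,
\[
Df_x^{-n}(z)=\begin{pmatrix}u&0\\O(K_nA_n)&v\end{pmatrix}+O(K_nA_n|z|),
\qquad|u|\asymp A_n,\quad|v|\asymp V_n.
\]
If $W$ has two lines, then also $\|Df_x^{-n}(z)\|\lesssim\max\{A_n,V_n\}$.
\end{lemma}

\begin{proof}
The derivative is a product $M_1\cdots M_n$. Here $M_j$ is the derivative of a branch of $f$ at a point $z_j$ with $|z_j|\lesssim\lambda^{n-j}|z|$. Fix $k\ge1$ with $\lambda^k\sup_\Lambda\|Df\|<1$. The upper right entry of the derivative of a branch vanishes on $\Lambda$. So, by~\eqref{flat}, that entry of $M_j$ is $O(|z_j|^k)$.

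Let $T_j$ be $M_j$ with this entry replaced by zero. The diagonal entries of $T_1\cdots T_j$ have moduli $\asymp A_j$ and $\asymp V_j$. Its lower left entry is $O(\sum_{i\le j}V_iA_j/A_i)=O(K_jA_j)$. Now
\[
M_1\cdots M_n-T_1\cdots T_n=\sum_jT_1\cdots T_{j-1}(M_j-T_j)M_{j+1}\cdots M_n .
\]
This has norm $\lesssim\sum_jK_nA_j(\lambda^{n-j}|z|)^k\lesssim K_nA_n|z|$, by the choice of $k$. If $W$ has two lines, we remove both off-diagonal entries and argue in the same way.
\end{proof}

Let $0<s<\dH\Lambda$. We must show that $D\ge s$. By Frostman's lemma there is a non-zero finite measure $\nu$ on $\Lambda$ with $\nu(B(x,r))\lesssim r^s$. We are free to restrict $\nu$ to any set of positive measure. So we assume that its support lies in the interior of a box $\Delta$ in one of our charts, and we let $E$ be the vertical line there.

We turn branches into loops as follows. Fix a finite cover of $\Lambda$ by small balls $B$, and for each of them a branch $c_B\colon\Delta\to B$. Suppose that $G\subset\operatorname{supp}\nu$ and $f^n(G)\subset B$. Let $g_1,\dots,g_N$ be the branches of $f^n$ on $B$ whose images meet $G$. For large $n$ the maps $g_i\circ c_B$ form a system, which we call the \emph{system of $G$}.

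We distinguish two cases, according to whether
\begin{equation}\label{strong}
\liminf_{n\to\infty}\frac1n\log\frac{A_n}{V_n}>0
\end{equation}
holds on a set of positive measure for some line of $W$.

\subsection{The case without a strong line}

Assume that~\eqref{strong} fails almost everywhere, for each line of $W$. Let $\eps>0$. We claim that for almost every $x$ there are infinitely many $n$ with
\begin{equation}\label{record}
\sup\|Df_x^{-n}\|\le2^{\eps n}V_n,\quad\text{and, if $W$ has two lines,}\quad V_n\le2^{\eps n}A_n .
\end{equation}
If $W$ has one line, the sequence $2^{\eps n/2}V_n/A_n$ is unbounded. At its record times $K_nA_n\le(n+1)2^{\eps n/2}V_n$, and Lemma~\ref{lem:shape} applies. If $W$ has two lines, exchanging them exchanges $A_n$ and $V_n$ up to constants. Since $\log(A_n/V_n)$ has bounded increments, it is $o(n)$ along a subsequence, and Lemma~\ref{lem:shape} applies again.

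By the Borel--Cantelli lemma, there are arbitrarily large $n$ for which~\eqref{record} holds on a set of measure at least $n^{-2}$. By the pigeonhole principle, this set has a subset $G$ of measure at least $n^{-5}$ on which $A_n\asymp A$ and $V_n\asymp V$ for some numbers $A$ and $V$, and for which $f^n(G)$ lies in one ball $B$.

Put $L=2^{\eps n}V$. Each $g_i(B)$ has diameter $\lesssim L$. The smaller singular value of $Dg_i$ is $\gtrsim AV/L$, so a neighbourhood of $g_i(B)$ of radius $\asymp AV/L$ has area $\lesssim AV$. Thus $g_i(B)$ is covered by $\lesssim L^2/(AV)$ balls of radius $AV/L$. Therefore
\[
n^{-5}\lesssim N\min\{L^s,\,L(AV/L)^{s-1}\}.
\]

Let $\mu\in\ME$ be the measure obtained from the system of $G$. Up to $O(\eps)$, its entropy is $\frac1n\log N$ and its exponents are $\chi_1=\frac1n\log(1/V)$ and $\chi_2=\frac1n\log(1/A)$. For one line this holds because $Df$ is triangular on $\Lambda$ and $A\lesssim L$. For two lines it follows from~\eqref{record}. Hence $\dL\mu\ge s-O(\eps)$.

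If $W$ has two lines, or if the exponent along its only line is $\chi_2$, then $\chi_2-\chi_1=O(\eps)$. In that case~\eqref{trivial} gives $D\ge s-O(\eps)$. Otherwise $W$ is the only smooth web, and the exponent along it is $\chi_1$. Then Proposition~\ref{prop:web} gives $D\ge\dL\mu$. Letting $\eps\to0$, we obtain $D\ge s$.

\subsection{The case with a strong line}

Now assume that~\eqref{strong} holds for $E$ on a set of positive measure. We compare the two scales $A_n$ and $V_n$, as one does for carpets~\cite{McM,LG}.

After restricting $\nu$, we have $K_n\le K$ and $V_n/A_n\to0$ uniformly on its support. If the loops in the system of some $G$ exchange the two lines of $W$, we precompose them with one fixed loop that does so. Below, either all of these loops will exchange the lines or none will, so we still have a system. For large $n$ each loop has an arbitrarily small ratio $V/A$. Hence the sum $K_\bullet$ along any composition of these loops is at most $CK$, with $C$ independent of $\Delta$ and of the cover.

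Shrink the vertical coordinate in all charts by a large multiple of $K$. Then take $\Delta$ and the balls $B$ small enough, restricting $\nu$ once more. By Lemma~\ref{lem:shape}, for large $n$,
\begin{equation}\label{matrix}
Dg(z)=u\left(\begin{pmatrix}1&0\\0&0\end{pmatrix}+R\right),\qquad|R_{ij}|\le\tfrac1{10},
\end{equation}
where $|u|$ is comparable to the number $A_\bullet$ of the branch $g$. This holds for each $g_i$ on a fixed multiple of $B$, and for each composition of the loops on $\Delta$. So the system of $G$ is dominated. Moreover, there is a constant $C_0$, independent of $G$ and $n$, such that all its projections $\pi_\theta$ belong to
\[
\Pi=\{\pi\in C^1(\Delta)\colon C_0^{-1}\le\partial_1\pi\le C_0,\ |\partial_2\pi|\le\partial_1\pi\}.
\]

For $\pi\in\Pi$ and $x,x'\in G\cap g_i(B)$ we have
\begin{equation}\label{strip}
|x-x'|\lesssim|\pi(x)-\pi(x')|+V_n(x).
\end{equation}
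To see this, start at $f^n(x')$ and follow the level curve of the first coordinate of $g_i$ to the height of $f^n(x)$. By~\eqref{matrix} this curve is nearly vertical. Its image under $g_i$ is a vertical segment of length $\lesssim|\det Dg_i|/A_n\asymp V_n$. Then move horizontally to $f^n(x)$. The image of this segment is tangent to $\cC_{1/2}$, so $\pi$ changes monotonically along it, at a rate comparable to arc length. This proves~\eqref{strip}.

For $p\ge0$, consider the following statement.
\begin{itemize}
\item[$(*_p)$] There are scales $r\to0$ and sets $G\subset\operatorname{supp}\nu$ with $\nu(G)\ge r^{o(1)}$ such that $\nu(G\cap\pi^{-1}J)\le r^{p-o(1)}$, uniformly over $\pi\in\Pi$ and intervals $J$ of length $r$.
\end{itemize}
It is true for $p=0$ and false for $p>1$. Suppose that $D<s$. We show that $(*_p)$ implies $(*_{p+s-D})$, which gives a contradiction.

Take $r$ and $G$ as in $(*_p)$. For $x\in G$ choose $n$ with $A_n(x)\asymp r$, so that $n\asymp\log(1/r)$. We pass to a subset of $G$, losing a power of $n$ in measure, so that:
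\begin{itemize}
\item $n$ is constant and $f^n(G)$ lies in one ball $B$;
\item $Df^nE$ is everywhere the same line of $W$ on $B$;
\item $V_n\asymp\rho$ for some $\rho\le r$, where $\log\rho\asymp\log r$;
\item the $N$ non-empty sets $G\cap g_i(B)$ have comparable measures.
\end{itemize}
The last item is possible because the number of branches is at most exponential in $n$.

Each $G\cap g_i(B)$ has measure $r^{o(1)}/N$, and $g_i(B)$ has diameter $\lesssim r$. So $(*_p)$ gives, for $\pi\in\Pi$ and $|J|\le r$,
\begin{equation}\label{count}
\#\{i\colon\pi(g_i(B))\cap J\ne\varnothing\}\le Nr^{p-o(1)}.
\end{equation}
The system of $G$ has exponents $\log(1/r)+O(1)$ and $\log(1/\rho)+O(1)$. By~\eqref{count} it satisfies $H(\omega_1\mid\theta,\pi_\theta(Z))\le\log(Nr^{p-o(1)})$, so that $\gamma\ge p-o(1)$. The bound in Proposition~\ref{prop:LY} increases with $\gamma$, and hence
\[
D\ge p+\frac{\log(Nr^p)}{\log(1/\rho)}-o(1),
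\quad\text{that is,}\quad Nr^p\le\rho^{p-D-o(1)}.
\]
Now let $|J|=\rho$. By~\eqref{strip}, each set $G\cap g_i(B)\cap\pi^{-1}J$ has diameter $\lesssim\rho$, and so has measure $\lesssim\rho^s$. With~\eqref{count} we obtain
\[
\nu(G\cap\pi^{-1}J)\le Nr^{p-o(1)}\rho^s\le\rho^{p+s-D-o(1)}.
\]
This is $(*_{p+s-D})$ at the scales $\rho$. Theorem~\ref{thm:main} is proved.\qed

\subsection{Details of Example~\ref{ex:gap}}

In finite smoothness Lemma~\ref{lem:shape} fails. We exploit this by copying digits from one coordinate of a carpet into the other. Along orbits with long runs of one kind of symbol, the copies appear well before the originals. Orbits typical for an invariant measure gain much less.

Let $r\ge2$ be an integer. Put $R=r+3$, $N=30R^2$ and $q=2^N$, and let $\beta\ge100q^2$ be a large integer. A \emph{symbol} consists of a type $\tau\in\{1,2\}$, one \emph{slow} digit and $N$ \emph{fast} digits, all digits lying in $\{1,\dots,q\}$. For this symbol, coordinate number $\tau$ is called slow and the other one fast. Each of its digits $c$ gives an \emph{entry} $2c+2q(\tau-1)$. To prefix an entry $e$ to a base-$\beta$ expansion means to apply $x\mapsto(e+x)/\beta$. For a symbol $i$, let $T_i$ be the affine map of $\bR^2$ that prefixes the slow entry to the slow coordinate and the $N$ fast entries to the fast coordinate.

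Let $\omega$ be a sequence of symbols, with types $\tau_j$ and slow digits $c_j$. A \emph{run} is a maximal block of symbols of one type. Let $l,l'\le\infty$ be the lengths of the first two runs, and put
\[
\psi(\omega)=4q\sum_{j\le l}c_j\beta^{-Rj}+4q\sum_{l<j\le\min\{l+l',\,5l\}}c_j\beta^{-R^2j}.
\]
Put $\psi_\tau(\omega)=\psi(\omega)$ if $\tau_1\ne\tau$, and $\psi_\tau(\omega)=0$ otherwise. Let $e_1,e_2$ be the standard basis. There is a unique bounded map $z$ such that
\[
z(i\omega)=T_i\big(z(\omega)+\psi_\tau(\omega)e_\tau\big),\qquad\tau=\text{the type of }i .
\]

In words, each place in the expansions of $z(\omega)$ holds one \emph{original} entry. Every run except the first also adds \emph{copies} $4qc_j$ to some of the places that it fills in its fast coordinate; they fit because $5R^2\le N$. So each place holds at most one copy. Its total content is even, is at most $\beta/10$, and determines both the original and the copy. Two points whose expansions differ within the first $k$ places are at distance at least $\beta^{-k}$.

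\emph{Smoothness.} We claim that
\begin{equation}\label{whitney}
|\psi_\tau(\omega)-\psi_\tau(\omega')|\le\beta^{-1}|z(\omega)-z(\omega')|^{r+1}.
\end{equation}
Assume that the left side is not zero, and let $j$ be the first index with $(\tau_j,c_j)\ne(\tau'_j,c'_j)$. The terms of $\psi(\omega)$ and $\psi(\omega')$ with smaller index coincide. So $j$ occurs in one of the two sums. There are two cases.

Case 1: $j$ lies in the first run of one of the sequences. Then the originals at place $j$ of the slow coordinate of that run differ. Put $k=j$.

Case 2: both first runs have length $l<j$, and $j$ lies in the second run of $\omega$, say. Consider place $l+R(j-l)$ in the fast coordinate of that run. In $z(\omega)$ it holds the copy of $c_j$. If $\tau'_j=\tau_j$, then in $z(\omega')$ it holds the copy of $c_j'\ne c_j$. Otherwise the second run of $\omega'$ has length $j-l-1\ge1$. That run still fills this place, but puts no copy there. Put $k=Rj$.

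In both cases $|z(\omega)-z(\omega')|\ge\beta^{-k}$, while the left side of~\eqref{whitney} is at most $\beta^{1-Rk}$. This proves~\eqref{whitney}.

By Whitney's extension theorem~\cite{Whi}, \cite[Chapter VI]{Ste}, with all derivatives prescribed to be zero, $\psi_\tau$ extends to a function on $\bR^2$ of $C^r$ norm at most $C_r/\beta$. We take $\beta$ so large that this is less than $1/10$. Then the maps $z\mapsto T_i(z+\psi_\tau(z)e_\tau)$ are contracting embeddings of $[-\frac12,\frac12]^2$ into its interior, with disjoint images. Their limit set $\Lambda$ is the set of all $z(\omega)$, and it is a $C^r$ repeller.

\emph{Invariant measures.} Let $\omega$ be typical for $\mu\in\ME$. We count the possibilities for the first $t$ places of both coordinates. Let $n\le t$ be the least number of symbols that fill them all, and say that the first coordinate is filled last. If only one type has positive frequency, there are no copies. Otherwise, by the ergodic theorem, the run containing $n$ and the next run end by time $n+o(t)$. So it is enough to know:
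\begin{itemize}
\item the types up to time $n+o(t)$;
\item the $2t$ original digits;
\item the slow digits of the symbols of type $2$ up to time $n$, of which there are at most $t/N+1$;
\item $o(t)$ further slow digits.
\end{itemize}
The slow digits of type $1$ up to time $n$ are among the originals. There are thus at most $2^tq^{2t+t/N+o(t)}$ possibilities, and
\[
\dH\mu\le\frac{2N+2}{\log\beta}.
\]

\emph{The limit set.} Fix the types so that run number $k\ge0$ has length $4^k$. Choose all digits independently and uniformly, and let $\nu$ be the law of $z(\omega)$.

For $k\ge1$, run $k$ starts in its fast coordinate after at most $(N/15+1)4^k$ places. It copies all $4^{k+1}$ slow digits of run $k+1$. These copies lie within the first
\[
(N/15+1+5R^2)4^k\le N4^{k-1}
\]
places, whereas the originals come after place $N4^k$. So for $N4^{k-1}\le t\le N4^k$, the first $t$ places of the two coordinates determine at least $2t+4t/N$ different digits. Hence $\nu(B(z,\beta^{-t}/2))\le q^{-2t-4t/N}$ for all $z\in\Lambda$ and $t\ge N$. Therefore
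\[
\dH\Lambda\ge\frac{2N+4}{\log\beta}.
\]

\subsection{Details of Example~\ref{ex:max}}

Let $\beta=300$. We use the symbols $0,1,\dots,10$, and call $0$ a \emph{marker}. Put $y(\omega)=\sum_j2\omega_j\beta^{-2j}$. If the first marker of $\omega$ has index $k$, put
\[
\psi(y(\omega))=\sum_{\substack{0<j<k\\ j\text{ not a square}}}2\omega_j\beta^{-k^2-j},
\]
and put $\psi(y(\omega))=0$ if there is no marker. If two sequences first differ at $j$, their values of $y$ differ by at least $\beta^{-2j}$, and their values of $\psi$ by at most $\beta^{-j^2}$. By Whitney's theorem~\cite{Whi}, $\psi$ extends to a $C^\infty$ function on $\bR$. For small $\eps>0$, the maps
\[
g_i(x,y)=\Big(\frac{x+\eps\,1_{\{i=0\}}\psi(y)}{\beta},\ \frac{y+2i}{\beta^2}\Big)
\]
are contracting embeddings of $[-\frac12,\frac12]^2$ into its interior, with disjoint images. Let $\Lambda$ be their limit set.

Call an index \emph{hidden} if its distance from the last marker at or before it is a square, zero included. A block of length $k$ that starts with its only marker has $\lceil\sqrt k\rceil$ hidden indices.

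Place the markers at the multiples of $k$. Then each symbol with a non-hidden index $i>k$ can be read at place $i+k^2$ of the expansion of $x/\eps$. So the projection of $\Lambda$ to the first axis has dimension at least $(1-\lceil\sqrt k\rceil/k)\log10/\log\beta$. Letting $k\to\infty$, we get
\[
\dH\Lambda\ge\log10/\log\beta .
\]

Now let $\mu\in\ME$. If markers have frequency zero, then $x=0$ almost everywhere, and $\dH\mu\le\log10/(2\log\beta)$. Otherwise the hidden indices of a typical sequence have a density $\kappa>0$. The point is determined up to $O(\beta^{-2t})$ by the positions of the markers up to $2t$, the first $t$ symbols, and the symbols with non-hidden indices in $(t,2t]$. Since
\[
\sum_{k\ge1}3^{-\lceil\sqrt k\rceil}=\sum_{i\ge1}(2i-1)3^{-i}=1,
\]
there are at most $3^{2\kappa t+o(t)}$ patterns of markers with $2\kappa t+o(t)$ hidden indices. So the total number of possibilities is at most $10^{2t+o(t)}(9/10)^{\kappa t}$. Hence $\dH\mu<\log10/\log\beta\le\dH\Lambda$.

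\end{document}
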